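\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Mg}{\mathcal M_g}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\Li}{\operatorname{Li}}

\begin{document}
\title[Short intervals, uniformly in the genus]{Closed geodesics in short
intervals, uniformly in the genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Psi_M(X;H)$ be the weighted number of closed geodesics with norm in
$(X,X+H]$ on a Weil--Petersson random surface $M$ of genus $g$. Rudnick
showed that its variance is asymptotic to $2H\log X$ if one first takes
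$g\to\infty$ and only then $X\to\infty$. We prove that, after removing a
set of surfaces of probability $O(g^{-c})$, the variance is $2H\log X+O(H)$
uniformly for $1\le H\le X\le\exp(g^c)$. We also treat higher moments, and
deduce a central limit theorem and square-root cancellation in the Prime
Geodesic Theorem with $X$ growing faster than any power of $g$.

The statement is optimal apart from the value of $c$: the exceptional set
is needed once $X\ge g^{12}$, and no exceptional set suffices when
$\log X/g^2\to\infty$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction: How long may the geodesics be?}

\subsection{Closed geodesics}
For a closed hyperbolic surface $M$, let $\Psi_M(X)$ count the oriented
closed geodesics of norm $e^{\ell}\le X$, each weighted by its primitive
length. This is the analogue of Chebyshev's function, and
$\Psi_M(X)\sim X$. Put
\[
\Psi_M(X;H)=\Psi_M(X+H)-\Psi_M(X).
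\]
We take $M$ at random in the moduli space $\Mg$, and write $\PP_g$ and
$\E_g$ for the Weil--Petersson probability and expectation.

\subsection{The large genus limit}
Rudnick \cite{Rud} proved that for $X\to\infty$ and $H=o(X)$,
\begin{equation}\label{eq:rudnick}
\lim_{g\to\infty}\E_g|\Psi_M(X;H)-H|^2\sim 2H\log X .
\end{equation}
Leung \cite{Leu} observed that $H\le X$ suffices, and proved a central
limit theorem when $H/\log X\to\infty$. In both works $X$ is fixed while
$g\to\infty$. The lengths then form a Poisson process, by a theorem of
Mirzakhani and Petri \cite{MP}.

For $X$ growing with $g$, Wu and Xue \cite{WX} showed that with high
probability the remainder in the Prime Geodesic Theorem is
$O(gX^{3/4+\varepsilon})$, and conjectured that $3/4$ can be replaced by
$1/2$. Their bound gives no asymptotic formula when $H<X^{3/4}$.

\subsection{Uniform results}
Our main result is:

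\begin{thm}\label{thm:main}
There are $c>0$ and sets $\G_g\subset\Mg$ with $\PP_g(\G_g)=1-O(g^{-c})$
such that, uniformly for $3\le X\le\exp(g^c)$ and $1\le H\le X$,
\[
\E_g\big(\one_{\G_g}|\Psi_M(X;H)-H|^2\big)=2H\log X+O(H).
\]
\end{thm}

The sets do not depend on $X$ or $H$. They are defined by conditions on
the systole, short tangles, the growth of the length spectrum and the
spectral gap. Theorem~\ref{thm:main} is a case of the next result, in
which $\E_\infty$ denotes expectation in the Poisson model of \cite{MP}.

\begin{thm}\label{thm:moments}
For every $k\ge2$ there are $c>0$ and sets $\G_g$ with
$\PP_g(\G_g)=1-O(g^{-c})$ such that for $j\le k$, $3\le X\le\exp(g^c)$ and
$1\le H\le X$,
\[
\E_g\big(\one_{\G_g}(\Psi_M(X;H)-H)^j\big)
=\E_\infty(\Psi(X;H)-H)^j+O(g^{-c}H^{j/2}).
\]
The sets and constants depend only on $k$.
\end{thm}

\begin{cor}\label{cor}
Let $X=X(g)\to\infty$ and $1\le H\le X$.
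\begin{enumerate}
\item If $\log X=g^{o(1)}$ and $H/\log X\to\infty$, then
$(\Psi_M(X;H)-H)/\sqrt{2H\log X}$ converges in distribution to a standard
Gaussian.
\item If $\log X\le g^c$ and $A(g)\to\infty$, then
$|\Psi_M(X)-X|\le A(g)\sqrt{X\log X}$ with probability tending to one.
\item There is $c'>0$ such that for $X\le g^{c'}$, Theorem~\ref{thm:main}
holds with $\G_g=\Mg$.
\end{enumerate}
\end{cor}

Part (1) is Leung's theorem as a joint limit. Part (2) gives, in its range
and for the weighted count, the exponent conjectured by Wu and Xue,
without the factor $g$.

\subsection{The limits of uniformity}
One might hope to dispense with the exceptional set, or with the upper
bound on $X$. Neither is possible.

\begin{thm}\label{thm:limits}
\begin{enumerate}
\item If $g$ is large, $X\ge g^{12}$ and $H=X/\log X$, then
$\E_g|\Psi_M(X;H)-H|^2\gg HX^{1/2}$.
\item If $\log X/g^2\to\infty$, there is $H=o(X)$ such that for no sets
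$\G_g$ does
\[
\E_g\big(\one_{\G_g}|\Psi_M(X';H')-H'|^2\big)\sim2H'\log X
\]
hold uniformly for $(X',X'+H']\subset(X,X+H]$, $H'\ge1$.
\end{enumerate}
\end{thm}

We do not determine the best exponents $c$ and $c'$. Nor do we know
whether the bound on $X$ can be dropped when $H\le X^{1-\varepsilon}$.

\subsection{The method}
In \eqref{eq:rudnick}, pairs of distinct geodesics contribute about $H^2$,
which cancels against the square of the mean. For us $H$ may be as large
as $\exp(g^c)$, so no fixed number of terms of an expansion in $1/g$ can
exhibit this cancellation. We split the indicator function of the interval
into low and high frequencies.

For the low frequencies we use the polynomial method of \cite{CGTV,MPvH},
following its adaptation to the Weil--Petersson model by Hide, Macera and
Thomas \cite{HMT}; only minor changes are needed for higher moments. See
also \cite{KT} for its use in counting eigenvalues of random covers.

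The main work concerns the high frequencies. If one geodesic of a tuple
somewhere stays away from the others, we construct a volume-preserving
flow on moduli space which changes its length and fixes the other lengths.
Repeated integration by parts, in the spirit of the Malliavin calculus,
then makes the tuple negligible. The remaining tuples consist of geodesics
which shadow each other, like the orbit pairs of Sieber and Richter
\cite{SR}. We count them by an encoding argument of the kind used for
random matrices and graphs \cite{FK,Bor}. As in \cite{Bor,AM}, it is
essential to discard tangles.

\section{Background}

\subsection{The Poisson model}
Sums over $\gamma$ run over primitive unoriented closed geodesics. Put
\[
\Theta(u)=\sum_\gamma u(\ell_\gamma),\quad
\Psi(u)=\sum_\gamma2\ell_\gamma\sum_{n\ge1}u(n\ell_\gamma),\quad
I(u)=\int_0^\infty2u(\ell)\sinh\ell\,d\ell .
\]
As $g\to\infty$ the lengths converge to a Poisson process of intensity
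$d\nu=(\cosh\ell-1)\,d\ell/\ell$ \cite{MP}. In that model the cumulants of
$\Theta(w)$ are $\int w^b\,d\nu$.

Let $X\ge3$ and $L=\log X$. Suppose $u$ is supported in $[L-1,L+2]$, with
$|u|\ll1$ and $\|u\|_1\ll\mu/X$, where $\mu\le X$. Write
$\Psi(u)=\Theta(w)$. Then $|w|\ll L$ and $\int|w|\,d\nu\ll\mu$. The terms
$n\ge2$ contribute $O(\mu/\sqrt X)$ to this integral, and
$\int w\,d\nu=I(u)+O(\mu/\sqrt X)$. Hence
\begin{equation}\label{eq:poisson}
\big(\E_\infty|\Psi(u)-I(u)|^{2k}\big)^{1/2k}\ll L(\mu^{1/2k}+\mu^{1/2}).
\end{equation}
For $\Psi(X;H)=\Theta(w)$ with $1\le H\le X$, the computations of
\cite{Rud} and \cite[\S3]{Leu} give
\begin{equation}\label{eq:cumulants}
\int w\,d\nu=H+O\Big(\frac H{\sqrt X}\Big),\qquad
\int w^2\,d\nu=2HL+O(H).
\end{equation}

\subsection{Weil--Petersson volumes}
We use Mirzakhani's integration formula \cite{Mir07}, also for integrands
depending on the geometry of the pieces \cite{WX22,AM}. With $m=2g-2+n$,
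we have \cite{Mir13,MZ}
\begin{equation}\label{eq:vol}
\begin{gathered}
V_{g,n}\le V_{g,n}(\mathbf x)\le e^{|\mathbf x|/2}V_{g,n},\qquad
1\ll V_{g,n}\ll(4\pi^2)^m\,m!,\\
V_g\gg g^{-2}(4\pi^2)^{2g-2}(2g-2)!,
\end{gathered}
\end{equation}
the bound $V_{g,n}\gg1$ being used only for large $g$. The expected number
of $\gamma$ with $\ell_\gamma\le\epsilon\le1$ is $O(\epsilon^2)$
\cite{Mir13}. On every surface, at most $3g-3$ have $\ell_\gamma\le1$, and
$O(ge^t)$ have $\ell_\gamma\le t$ \cite{Bus}.

We also need the effective expansions of
\cite[Theorem 4.2, Lemma 4.18, Corollary 4.1]{HMT} (see also
\cite[\S2.3]{Cusps}), in the following form. There is $C$ such that for
$a,b,|\mathbf x|\le q$ and $1\le b\le2a$, there is a polynomial
$P_{a,b,\mathbf x}$ of degree at most $q$ with
\begin{equation}\label{eq:HMT}
\Big|\frac{V_{g-a,b}(\mathbf x)}{V_g}-P_{a,b,\mathbf x}(1/g)\Big|
\le\frac{(Cq)^{Cq}}{g^{q+1}},\qquad g\ge(Cq)^C .
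\end{equation}

\subsection{The trace formula}
Write the Laplace eigenvalues as $\lambda_n=\frac14+r_n^2$. For even $F$
supported in $[-T,T]$, $T\ge2$, put
\[
Y_F=\Theta(w_F),\qquad
w_F(\ell)=\sum_{n\ge1}\frac{\ell F(n\ell)}{\sinh(n\ell/2)} .
\]
Selberg's formula reads
\[
\sum_{n\ge0}\widehat F(r_n)
=(g-1)\int_\R r\tanh(\pi r)\widehat F(r)\,dr+Y_F .
\]
We have $|w_F(\ell)|\ll\|F\|_\infty\ell e^{-\ell/2}$ for $\ell\ge1$, and
$|w_F(\ell)|\ll\|F\|_\infty\log(2/\ell)$ for $\ell\le1$. Also
$\int w_F\,d\nu=\widehat F(i/2)+O(T\|F\|_\infty)$. Therefore
\begin{equation}\label{eq:poissonY}
\E_\infty|Y_F-\widehat F(i/2)|^j\ll_j(T\|F\|_\infty)^j .
\end{equation}
Let $N_M=g+\sum_n(1+\lambda_n)^{-2}$. The trace formula for a fixed
$F\ge0$ supported in $[-1,1]$, with $\widehat F(r)\asymp(1+r^2)^{-2}$ on
$\R$, gives $N_M\ll g+\sum_{\ell_\gamma\le1}\log(2/\ell_\gamma)$. By
H\"older's inequality and the counts above,
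\begin{equation}\label{eq:apriori}
\E_gN_M^j\ll_jg^j,\qquad
\E_g\Theta(|w_F|)^j\ll_j(ge^T\|F\|_\infty)^j .
\end{equation}

\subsection{The cosine formula}
For any closed geodesic $\alpha$, let $\partial_\alpha$ be the Hamiltonian
vector field of $\ell_\alpha$ on Teichm\"uller space. It preserves the
volume and $\ell_\alpha$. With a suitable normalization \cite{Wol,Gol},
\begin{equation}\label{eq:cos}
\partial_\alpha\ell_\beta=\sum_p\cos\vartheta_p .
\end{equation}
The sum is over transverse crossings, and $\vartheta_p\in(0,\pi)$ is the
counterclockwise angle from $\alpha$ to $\beta$, which does not depend on
orientations. If $\beta_p$ is the product of the two loops at $p$, then
\begin{equation}\label{eq:trig}
\cos\vartheta_p=\pm\,
\frac{\cosh(\ell_{\beta_p}/2)-\cosh(\ell_\alpha/2)\cosh(\ell_\beta/2)}
{\sinh(\ell_\alpha/2)\sinh(\ell_\beta/2)} .
\end{equation}
The classes $\beta_p$ and the signs do not depend on the metric.

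\subsection{Parameters}
Fix $k\ge2$ and put
\[
K=\lfloor g^\kappa\rfloor,\qquad s=\frac{\log g}{200},\qquad D=160\log K .
\]
The constant $\kappa>0$ is chosen last, small in terms of $k$, and $g$ is
large. Implied constants, including those in exponents, and the constant
$\delta>0$ depend on $k$ but not on $\kappa$. So we may assume that each
factor $K^{O(1)}$ we meet is less than $g^{\delta/2}$, and that $D/s$ is
small.

\section{Low frequencies}

\begin{prop}\label{prop:poly}
For each $j$ there is $C$ with the following property. Let $F$ be smooth,
even and supported in $[-T,T]$, with $|\widehat F(r)|\le B(1+|r|)^{-4}$ on
$\R\cup i[0,\frac12]$. Then for $g\ge T^C$,
\[
\E_gY_F^j=\E_\infty Y_F^j+O_j(B^jT^C/g).
\]
\end{prop}

\begin{proof}
Take $B=1$ and $q=\lceil C'T\rceil$, with $C'$ large in terms of $j$. We
first find a polynomial $P$ of degree at most $q$ such that
\begin{equation}\label{eq:P}
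|\E_gY_F^j-P(1/g)|\le1/g\qquad\text{for all } g\ge g_0=q^{O(1)} .
\end{equation}
Expand $Y_F^j$ over $j$-tuples. A tuple fills a subsurface with at most
$j$ components, some of which may be simple geodesics. Its area and
boundary length are $O(T)$ \cite{WX22}, and hence so is its number of
boundary curves. Let the largest complementary component have genus $g-a$
and $b$ boundary curves. Its area is $\gg g/T$.

By the integration formula, the tuples with $a\le q$ contribute
\[
\sum_{a,b}\int\frac{V_{g-a,b}(\mathbf x)}{V_g}\,d\Phi_{a,b}(\mathbf x),
\]
where the signed measures $\Phi_{a,b}$ are supported in $|\mathbf x|\le q$
and are the same for all $g\ge10q$. Apply this identity in genus $10q$,
with $|w_F|$ in place of $w_F$. By \eqref{eq:vol} and \eqref{eq:apriori},
the total variation of $\Phi_{a,b}$ is at most $q^{O(q)}$. So by
\eqref{eq:HMT} the contribution is $P(1/g)+O(q^{O(q)}g^{-q-1})$.

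If $a>q$, the complement of the largest component has at most $j$
components, and one of them has absolute Euler characteristic at least
$q/j$. Thus a multicurve of length $l=O(T)$ cuts $M$ into two connected
pieces, both of absolute Euler characteristic at least $q/j$. By the
integration formula and \eqref{eq:vol}, this has probability at most
\[
g^{O(1)}\binom{2g-2}{\lceil q/j\rceil}^{-1}e^{l}
\sum_n\frac{l^{2n}}{(2n)!}\le g^{O(1)}e^{O(T)}(q/g)^{q/j}.
\]
Cauchy--Schwarz and \eqref{eq:apriori} now give \eqref{eq:P}.

By the trace formula $|Y_F|\ll N_M$. So $Q(x)=x^jP(x)$ is $O(1)$ at all the
points $1/g$, $g\ge g_0$, which are $g_0^{-2}$-dense in $[0,1/g_0]$. On
this interval Markov's inequality gives $\sup|Q'|\ll q^2g_0\sup|Q|$. We may
assume $g_0\ge q^3$, and then $\sup|Q|\ll1$. Hence
$\sup|Q^{(j+1)}|\ll(q^2g_0)^{j+1}$, and Taylor's formula gives
$|P(1/g)-P(0)|\le T^{O(1)}/g$. Finally
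$P(0)=\lim_g\E_gY_F^j=\E_\infty Y_F^j$, by \cite{MP} and the boundedness
of the higher moments, which follows from \eqref{eq:P}.
\end{proof}

We need a filter for the small eigenvalues. A Bernstein polynomial of a
step function, evaluated at $\cos r$, gives an even trigonometric
polynomial $\eta_K$ of degree $O(K^6)$ with $0\le\eta_K\le1$ on
$\R\cup i[0,\frac12]$ and
\[
\eta_K\le e^{-K^2}\ \text{on }\R\cup i[0,1/K],\qquad
\eta_K\ge1-e^{-K^2}\ \text{on }i[2/K,1/2].
\]
Let $\A$ be the event $\lambda_1\ge\frac14-K^{-2}$. As in \cite{HMT},
\begin{equation}\label{eq:gap}
\PP_g(\A^c)\le K^{O(1)}/g .
\end{equation}
Indeed, fix a nonzero even $F_0\ge0$ in $C_c^\infty$ with
$\widehat F_0\ge0$, and let $\widehat F=\widehat F_0\eta_{2K}$, so that
$\|F\|_\infty\ll e^{-K^2}$. Then
$\one_{\A^c}\ll\sum_{n\ge1}\widehat F(r_n)$. The expectation of this sum is
at most $K^{O(1)}/g$ by the trace formula, Proposition~\ref{prop:poly} and
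\eqref{eq:poissonY}.

\begin{prop}\label{prop:low}
Let $L=\log X\le K$. Let $u$ be smooth and supported in
$[L-2,L+3]\cap[\frac1{20},\infty)$, with $|u^{(i)}|\le B$ for $i\le4$. For
$j\le2k$ the quantities
\[
\E_g\big(\one_\A(\Psi(u)-I(u))^j\big)\quad\text{and}\quad
\E_\infty(\Psi(u)-I(u))^j
\]
are at most $K^{O(1)}(B\sqrt X)^j$ in absolute value, and differ by at
most $K^{O(1)}g^{-1/2}(B\sqrt X)^j$.
\end{prop}

\begin{proof}
For $F(x)=2\sinh(|x|/2)u(|x|)$ we have $\Psi(u)=Y_F$,
$I(u)=\widehat F(i/2)$ and
$\widehat F(r)\ll BX^{1/2+|\operatorname{Im}r|}(1+|r|)^{-4}$. Split
$F=F_1+F_2$ with $\widehat F_2=\widehat F\eta_K$. Then
$\widehat F_1(i/2)$ and $\|F_2\|_\infty$ are $O(BXe^{-K^2})$.

On $\A$ the trace formula gives
$Y_{F_2}-\widehat F_2(i/2)\ll BXe^{-K^2}N_M$. In the Poisson model this
difference is negligible by \eqref{eq:poissonY}. So in both models we may
replace $\Psi(u)-I(u)$ by $Y_{F_1}$. The function $F_1$ satisfies the
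hypothesis of Proposition~\ref{prop:poly} with $T\ll K^6$ and with
$O(B\sqrt X)$ in place of $B$. Apply that proposition and
\eqref{eq:poissonY}, and insert $\one_\A$ by Cauchy--Schwarz and
\eqref{eq:gap}.
\end{proof}

\section{Typical surfaces}

\subsection{A smooth cutoff}
Call a function \emph{tame} if $|\partial_\alpha^ia|\le K^{O(i)}$ for
$1\le i\le K$ and all $\alpha$ with $\ell_\alpha\le K$. The formulas of
Leibniz and Fa\`a di Bruno of order $i\le K$ have $K^{O(i)}$ terms, so they
are harmless in such estimates.

\begin{lem}\label{lem:tame}
Where the systole is at least $1/K$, the functions $\ell_\beta$ (for
$\ell_\beta\le3K$) and $\partial_{\alpha'}\ell_\beta$ (for
$\ell_{\alpha'}\le K$, $\ell_\beta\le2K$) are tame.
\end{lem}

\begin{proof}
Two geodesics of length $K^{O(1)}$ cross $K^{O(1)}$ times, since two arcs
of length $1/4K$ cross at most once. Put $c_\beta=\cosh(\ell_\beta/2)$. By
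\eqref{eq:cos} and \eqref{eq:trig},
\[
\partial_\alpha c_\beta=\frac1{2\sinh(\ell_\alpha/2)}
\sum_p\pm(c_{\beta_p}-c_\alpha c_\beta).
\]
Here $\ell_{\beta_p}\le\ell_\alpha+\ell_\beta$, so
$c_{\beta_p}\le2c_\alpha c_\beta$. As $\partial_\alpha\ell_\alpha=0$,
iteration gives $|\partial_\alpha^ic_\beta|\le K^{O(i)}c_\beta$. The first
claim follows since $c_\beta-1\gg c_\beta/K^2$. The second follows from the
first and \eqref{eq:trig}.
\end{proof}

Let $\sigma_0$ increase from $0$ on $(-\infty,0]$ to $1$ on $[1,\infty)$,
with $|\sigma_0^{(i)}|\le(Ci)^{2i}$, and put $\sigma=\sigma_0^{K^4}$.
Distinguishing whether $\sigma_0\ge e^{-1/K}$ or not, we find
\[
|\sigma^{(i)}|\le K^{O(i)}(\sigma+e^{-K^2}),\qquad i\le K .
\]
Suppose $Z$ is a sum with $e^{O(K)}$ nonzero terms, each a product of one
or two factors $\sigma(\text{tame})$ and possibly of a factor
$e^{-\ell_\gamma}$. It follows that
\begin{equation}\label{eq:sumrule}
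|\partial_\alpha^iZ|\le K^{O(i)}(Z+1).
\end{equation}
In particular the functions $\sigma(aZ+b)$ used below are tame.

Let $S$ range over the embedded pairs of pants and one-holed tori with
geodesic boundary. Define
\begin{gather*}
Z_1=\sum_\gamma\sigma(3-K\ell_\gamma),\qquad
Z_2=\sum_S\sigma(\log g+1-\ell(\partial S)),\\
Z_3=\sum_\gamma e^{-\ell_\gamma}\sigma(2K+1-\ell_\gamma),\\
\chi_0=\sigma(1-Z_1-Z_2)\,\sigma(2-Z_3/K^2),\qquad\chi=\chi_0^{2k+1},\qquad
\G=\{\chi_0=1\}\cap\A .
\end{gather*}
Then $\chi_0$ and $\chi$ are tame.

Monk and Thomas \cite{MT} proved two facts. For $0<a<1$, some $S$ has
$\ell(\partial S)\le2a\log g$ with probability $O(g^{a-1}\log^2g)$. If no
$S$ has $\ell(\partial S)\le2l$, then the deck transformations moving a
given point by less than $l/2$ lie in a cyclic group. So a surface
$M=\Gamma\backslash\HH$ with $\chi_0>0$, which we call \emph{good},
satisfies:
\begin{itemize}
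\item[(G1)] The systole is at least $1/K$.
\item[(G2)] The elements of $\Gamma$ moving a given point by at most $25s$
lie in a cyclic group. Hence a ball of radius $10s$ contains at most $K^2$
points of any orbit.
\item[(G3)] For $t\le2K$, at most $K^3e^t$ primitive geodesics have length
$\le t$.
\end{itemize}

Take $F(x)=F_0(x/3K)/\cosh(x/2)$, where $F_0\ge0$ is a fixed even bump
equal to $1$ on $[-1,1]$. Then $Z_3\ll Y_F$, and
Proposition~\ref{prop:poly} with $B\ll K$ and \eqref{eq:poissonY} give
$\E_gZ_3\ll K$. Since $\PP_g(Z_1+Z_2>0)\ll K^{-2}$, we obtain with
\eqref{eq:gap}
\begin{equation}\label{eq:PG}
\PP_g(\G^c)\ll1/K .
\end{equation}

\subsection{Moving one length}

\begin{prop}\label{prop:move}
Let $\gamma_1,\dots,\gamma_m$, $m\le2k$, be primitive geodesics of length
at most $2K$ on a good surface. Suppose some point of $\gamma_1$ is at
distance more than $D$ from $\gamma_2\cup\dots\cup\gamma_m$ (no condition
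if $m=1$). Then there is a closed geodesic $\alpha$ which crosses none of
$\gamma_2,\dots,\gamma_m$, with $\ell_\alpha\le K-1$ and
$|\partial_\alpha\ell_{\gamma_1}|\ge K^{-5}$.
\end{prop}

\begin{proof}
Lift the point to $p\in\HH$, lying on a lift $\lambda_0$ of $\gamma_1$, and
identify $\partial\HH$ with the circle of directions at $p$. Let
$\mathcal L$ be the set of lifts of all the $\gamma_i$, and $\mathcal L_0$
the set of those meeting $B(p,D)$. The latter are lifts of $\gamma_1$.

\emph{Choice of directions.} Consider the endpoints of $\mathcal L_0$, and
the fixed points of the elements $b\ne1$ with $d(p,bp)\le D$. By (G2) there
are at most $n=K^4$ such points. Choose arcs $G_\pm$ of length $\gg1/n$, at
distance $\gg1/n$ from these points, on opposite sides of $\lambda_0$ and
at angle at least $\pi/4$ from its endpoints. For $\xi_\pm\in G_\pm$ put
\[
\mathcal C(\xi_+,\xi_-)=\sum_\lambda\cos\vartheta_\lambda ,
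\]
summed over the $\lambda\in\mathcal L_0$ separating $G_+$ from $G_-$, where
$\vartheta_\lambda$ is the angle from the line $\xi_-\xi_+$ to $\lambda$.

Take coordinates with $p=i$, $\xi_-=\infty$ and $\xi_+=x$. The term of
$\lambda=(a,b)$ is $\pm(2x-a-b)/(b-a)$, with the same sign for all
$\lambda$. The term of $\lambda_0$ has slope $\gg1$ in absolute value.
Therefore $|\mathcal C|\gg1/n$ somewhere. Each term has Lipschitz constant
$O(n)$ on $G_+\times G_-$. So with $\epsilon=n^{-4}$ there are arcs
$I_\pm$ of length $\epsilon$, whose concentric triples $3I_\pm$ lie in
$G_\pm$, such that $\mathcal C$ has constant sign and
$|\mathcal C|\ge K^{-5}$ on $3I_+\times3I_-$. Note that
$e^{-D/2}=\epsilon^5$.

A point at distance $t$ from $p$ on a geodesic is seen within angle
$O(e^{-t})$ of one of its endpoints. So no member of $\mathcal L$ meets the
set of points with direction in $3I_\pm$ and distance in $[D/2,D]$. This
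set lies in a single component $\Omega_\pm$ of
$\HH\setminus\bigcup\mathcal L$, which is convex.

\emph{A loop in each direction.} Drop the sign $\pm$. Let $A_t$ be the set
of $z\in\Omega$ with direction interior to $I$ and $t-1<d(p,z)<t+2$.
Suppose that $A_t$ embeds in $M$ for each
$t=D,D+1,\dots,D+\lceil2\log g\rceil$.

The part of $\partial\Omega$ in the corresponding open region then projects
at most two-to-one onto $\bigcup\gamma_i$, apart from finitely many points.
So it has length at most $2K^2$. Hence the rays from $p$ with direction in
$I$ which leave $\Omega$ during $[t,t+1]$ have angular measure
$O(K^2e^{-t})$. Summing over $t$, at least half of $I$ survives to the last
value of $t$. There $A_t$ has area $\gg\epsilon e^t\ge g^2$, which exceeds
the area of $M$.

So there are $t\ll\log g$ and $b\ne1$ with $z,bz\in A_t$, and then
$b\Omega=\Omega$. We have $d(p,bp)>D$. Otherwise $3I$ is at distance
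$\gg1/n$ from the fixed points of $b$. In a coordinate in which $b$ is a
dilation, $3I$ then has logarithmic length $O(n\epsilon)<1/K$. By (G1), $b$
moves the half-plane over $3I$ off itself, whereas this half-plane
contains both $z$ and $bz$.

Since $|d(p,z)-d(p,bz)|\le3$, the Gromov products $(bz\,|\,bp)_p$ and
$(z\,|\,b^{-1}p)_p$ are at least $D/2-2$. Thus \emph{both} $bp$ and
$b^{-1}p$ have direction within $O(e^{-D/2})$ of $I$. Also
$d(p,bp)\ll\log g$.

\emph{The geodesic $\alpha$.} Let $\alpha$ correspond to $b_+b_-$, so that
$\ell_\alpha\ll\log g$. The invariant polygon
$\dots,b_-^{-1}p,\ p,\ b_+p,\ b_+b_-p,\dots$ has sides longer than $D$ and
angles at least $\pi/3$. So from each vertex, its two limit points are seen
within angle $O(e^{-D})$ of the adjacent sides. Hence the axis of $b_+b_-$
runs from $3I_-$ to $3I_+$, and its image under $b_+^{-1}$ runs from $3I_+$
to $3I_-$.

One period of the axis therefore passes from $\Omega_-$ to $\Omega_+$
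inside $B(p,D)$, and then from $\Omega_+=b_+\Omega_+$ to
$b_+\Omega_-=b_+b_-\Omega_-$ inside $B(b_+p,D)$. By convexity it has no
other crossings. So $\alpha$ crosses only $\gamma_1$. By \eqref{eq:cos},
$\partial_\alpha\ell_{\gamma_1}$ is the sum of two values of $\mathcal C$
on $3I_+\times3I_-$.
\end{proof}

\section{Geodesics which shadow each other}

In this section $M$ is good, $L\le K$, and tuples consist of $m\le4k$
primitive geodesics with lengths in $[L-4,L+4]$. Everything remains valid
with $2^aD$ in place of $D$, for $a\le2k+1$.

A tuple, with repetitions allowed, is \emph{covered} if every member lies
within distance $D$ of the union of the other members. A point of
$\tilde\gamma_i\subset\HH$, or its image on $\gamma_i$, is
\emph{irregular} if it is
\begin{itemize}
\item[(a)] within $3D$ of lifts of $\gamma_j$ and $\gamma_{j'}$, with
$i,j,j'$ distinct; or
\item[(b)] within $3D$ of another lift of $\gamma_i$; or
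\item[(c)] within $5D$ of a lift of a closed geodesic of length $\le2s$.
\end{itemize}
The \emph{index} of the tuple is the largest size of a set of irregular
points which is $4s$-separated along each member.

\begin{prop}\label{prop:count}
The number of covered $m$-tuples of index $J$ in which some geodesic occurs
exactly once is at most $(K^{O(1)}g^{-\delta})^{J+1}e^{mL/2}$.
\end{prop}

If $L\le10s$ there are no such tuples: by (G2), distinct geodesics are then
more than $D$ apart. So assume $L>10s$.

\subsection{Encoding}

\begin{lem}\label{lem:partner}
In a covered tuple, let an arc of $\tilde\gamma_i$ of length at least $2D$
have no point of type (a) or (b). Then exactly one other member $\gamma_j$,
its \emph{partner}, comes within $3D$ of it. The arc stays within $D$ of a
single lift of $\gamma_j$.
\end{lem}

\begin{proof}
The parts of the arc within $D$ of the various members are closed and
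disjoint, and they cover it. This gives the first claim.

Let $\lambda$ be a lift of $\gamma_j$ within $D$ of the midpoint. A point
of $\lambda$ within $2D$ of the arc is within $D$ of a lift of a member
other than $\gamma_j$. That lift comes within $3D$ of the arc, so it is
$\tilde\gamma_i$. Consider the points of $\lambda$ whose orthogonal
projection lies on the arc. They form an interval, on which the distance to
$\tilde\gamma_i$ omits the values in $(D,2D]$. So this distance is at most
$D$ throughout, and the projection is the whole arc.
\end{proof}

Choose an order of the members, and a base point and orientation on each.
Call $t\in[0,\ell_{\gamma_i}]$ \emph{marked} if $\gamma_i(t)$ is within
$3D$ of an earlier member, or within $3D$ of $\gamma_i([0,t-s])$, or is of
type (c). The final time is marked. Call $t$ \emph{free} if $[t,t+s]$
contains no marked time.

\begin{lem}\label{lem:code}
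Fix the members preceding $\gamma_i$. Among covered tuples of index at most
$J$ in which the free times of $\gamma_i$ have measure at most $\Phi$,
there are at most $gK^{O(J+1)}e^\Phi$ possibilities for $\gamma_i$.

If the base point is within $3D$ of an earlier member, the factor $g$ may
be omitted, and one may use only the marks coming from earlier members.
\end{lem}

\begin{proof}
Traverse $\gamma_i$ by the following moves. At time $t$:
\begin{enumerate}
\item if an arc $[t,t']$ of $\tilde\gamma_i$, with $t'>t+s$, stays within
$D$ of one lift of an earlier member, go to the largest such $t'$;
\item otherwise, go to the last marked time in $(t,t+s]$, if there is one;
\item otherwise, let $t^*$ be the next marked time; go to $t^*-s$ through
free times, and then to $t^*$.
\end{enumerate}
Two consecutive moves advance by at least $s$. The irregular points are
covered by $J$ arcs of length $8s$. Each of the $O(J+1)$ remaining arcs is
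crossed in $O(1)$ moves: by move (1) and Lemma~\ref{lem:partner} if its
partner is earlier, and otherwise because it has no marked time except
within $3D$ of the final time. So there are $O(J+1)$ moves.

Fix a maximal $1$-separated set in $M$, and call the lifts of its elements
\emph{net points}. By (G1), a ball of radius $t$ contains $K^{O(1)}e^t$ net
points. Replace each stopping point on $\tilde\gamma_i$ by a net point
within distance $1$, the last being the translate of the first. The
resulting polygon, modulo $\Gamma$, determines $\gamma_i$ and stays within
distance $1$ of it.

There are $gK^{O(1)}$ choices for the first vertex, or $K^{O(1)}$ if it is
near an earlier member. Recording the type and integer length of a step
costs $K^{O(1)}$. A free step of length $t$ has $K^{O(1)}e^t$ possible
ends. Move (1) has $K^{O(1)}$, since by (G2) only $K^{O(1)}$ lifts of
earlier members pass within $D+1$ of the current vertex.

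Any other step has length at most $s$ and ends at a marked time. Its end is
therefore within $O(D)$ of a lift of an earlier member, of a translate of
the polygon built so far, or of the axis of an element of length $\le2s$.
The first two sets have length $K^{O(1)}$ in $M$, and at most one such axis
is in reach, by (G2). By (G2) again there are $K^{O(1)}$ possible ends.
\end{proof}

\begin{lem}\label{lem:self}
At most $K^{O(1)}e^{L-s}$ geodesics have a point of type (b).
\end{lem}

\begin{proof}
Let $\gamma\in\Gamma$ also denote the translation along $\tilde\gamma$.
There are a net point $x$, an element $b\ne1$ and an integer $t\le L/2+3$
with $d(x,bx)\le t+O(D)$ and $d(bx,\gamma x)\le L-t+O(D)$.

If $b$ has translation length $l$, then $x$ is within
$(t-l)/2+O(D)$ of its axis. This leaves $K^{O(1)}e^{(t-l)/2}$ choices of
$x$ modulo the centralizer. Summing over conjugacy classes by (G1) and
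(G3), there are $K^{O(1)}e^t$ pairs $(x,b)$ modulo $\Gamma$. A ball of
radius $\rho\ge s$ is covered by $O(e^{\rho-s})$ balls of radius $s+1$. So
by (G2) there are $K^{O(1)}e^{L-t-s}$ choices of $\gamma x$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:count}}
Fix base points, and choose the order and the orientations uniformly at
random. Every point is within $D$ of another member. So, whatever the
orientation, it is free with probability at most $1/2$.

We claim that within $2s$ of each irregular point there is an arc of length
$s$ on which this probability is at most $5/12$. A point of type (a) is
marked with probability at least $2/3$, and this gives
$\frac12(\frac13+\frac12)$ on an adjacent arc. A point which is marked in
one orientation for all orders gives $1/4$ on the arc preceding it. This
applies to type (c). It also applies to type (b) when the two nearby points
are more than $s$ apart along $\gamma_i$.

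In the remaining case some $b\ne1$ moves a point $z\in\tilde\gamma_i$ by at
most $s+3D$, and $[z,bz]$ lies within $3D$ of the arc between the two
points. By (G1), the midpoint of $[z,bz]$ is within $\log K+O(1)$ of the
axis of $b$. So that arc contains a point of type (c), proving the claim.

Hence for some order and orientations, the total free measure is at most
$mL/2-Js/12+O(1)$. By Lemma~\ref{lem:code} the number of tuples is at most
\[
g^mK^{O(J+1)}e^{mL/2-Js/12}.
\]
This suffices when $J\ge4800m$. For smaller $J$ it is enough to prove the
bound $K^{O(1)}e^{mL/2-s/6}$.

Suppose first that there is a point of type (a). Fix the orientations and
use only the marks from earlier members. Base each member at a marked point
if it has one; otherwise it is entirely free, and we count it by (G3).
Averaging over the order gives free measure at most $mL/2-s/6+O(1)$, and
now Lemma~\ref{lem:code} applies without the factor $g$.

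If there is no point of type (a), then by connectedness each member has a
single partner, so the tuple splits into $m/2$ covered pairs. Count the
first member of each pair by (G3). The second has no free times, so it has
$K^{O(1)}$ possibilities. Some pair consists of distinct geodesics. Each of
these has a point of type (b), since otherwise Lemma~\ref{lem:partner}
would force them to coincide. Lemma~\ref{lem:self} then saves a factor
$e^{-s}$. \qed

\subsection{Tuples of small rank}
A \emph{$D$-chain} is a sequence of members, each having a point at
distance more than $D$ from the union of the preceding ones. Let $r_D\ge1$
be the greatest length of a $D$-chain.

\begin{cor}\label{cor:rank}
For $r<m\le2k$, the number of $m$-tuples of distinct geodesics with
$r_D\le r$ is at most $K^{O(1)}g^{-\delta}e^{rL}$.
\end{cor}

\begin{proof}
For some $D'=2^aD$ with $a\le m$ we have $r_{D'}=r_{2D'}=r'\le r$. Take a
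$2D'$-chain $\beta_1,\dots,\beta_{r'}$, and put
$U_i=\beta_1\cup\dots\cup\beta_i$. Any other member $\gamma$ lies within
$D'$ of $U_{r'}$. Let $i$ be least such that $\gamma$ lies within $D'$ of
$U_i$. Then $\beta_i$ lies within $D'$ of $U_{i-1}\cup\gamma$, since
otherwise inserting $\gamma$ before $\beta_i$ gives a longer $D'$-chain.

So $\gamma$, $\beta_i$ and two copies of every other $\beta$ form a
$2r'$-tuple which is covered at distance $D'$. Let $J$ be the largest index
of these tuples, as $\gamma$ varies. Count a tuple attaining it by
Proposition~\ref{prop:count}. Each remaining $\gamma$, placed last in its
own tuple, has no free times, and so has $K^{O(J+1)}$ possibilities by
Lemma~\ref{lem:code}. Now sum over $J$.
\end{proof}

\section{The variance and higher moments}

\subsection{Plan of proof}
Fix an even Schwartz function $\varphi$ with $\widehat\varphi=1$ on
$[-1,1]$, and let $\varphi_R(x)=R\varphi(Rx)$. Put $R_0=K^{C_0}$, with
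$C_0$ large. Call $u$ \emph{oscillating} if
$u=\omega\cdot(v-v*\varphi_R)$, where $R\ge R_0$, $v$ is bounded with
$\|v\|_1\le K^{O(1)}$, and $\omega$ is supported in $[L-3,L+3]$ with
$|\omega^{(i)}|\le K^{O(i+1)}$ for $i\le K$. By Fourier inversion,
\begin{equation}\label{eq:V}
v-v*\varphi_R=V^{(K)},\qquad\|V\|_\infty\le K^{O(1)}R^{1-K}.
\end{equation}
In particular $\int u\,d\nu$ and $I(u)$ are $O(e^{-K})$ when $u$ is
supported in $(0,\infty)$ and $L\le K$.

We first show that off-diagonal sums with an oscillating factor are small.
We then distinguish two cases. For short intervals the moments come from
the diagonal terms of the oscillating part. For long intervals they come
from the smooth part.

\subsection{The off-diagonal}
Let $\sum^*$ denote a sum over tuples of distinct primitive geodesics.

\begin{prop}\label{prop:high}
Let $0\le L\le K$, $m\le2k$, $0<h\le1$ and $\mu=he^L$. Let
$u_1,\dots,u_m$ be supported in $[L-3,L+3]$, with $|u_i|\le K^{O(1)}$ and
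$\|u_i\|_1\le K^{O(1)}h$. Then
\begin{equation}\label{eq:positive}
\E_g\Big(\chi\prod_i\Theta(|u_i|)\Big)\le K^{O(1)}(\mu+\mu^m).
\end{equation}
If $\mu\ge1$ and $u_1,\dots,u_j$ are oscillating, with $j\ge1$, then
\begin{equation}\label{eq:off}
\Big|\E_g\Big(\chi\sum\nolimits^*\prod_iu_i(\ell_{\gamma_i})\Big)\Big|
\le K^{O(1)}g^{-\delta}\mu^{m-j/2}.
\end{equation}
\end{prop}

\begin{proof}
Write $\ell_i=\ell_{\gamma_i}$. For a tuple, an index $i$ and a set
$\mathcal I$ of other indices, put
\[
W_{i,\mathcal I}=\sum_\alpha\psi_\alpha,\qquad
\psi_\alpha=\sigma(K-\ell_\alpha)\,\sigma(2K^{10}\rho_\alpha^2-1),\qquad
\rho_\alpha=\partial_\alpha\ell_i .
\]
The sum is over the $\alpha$ crossing no $\gamma_{i'}$ with
$i'\in\mathcal I$. This is a topological condition, and it implies
$\partial_\alpha\ell_{i'}\equiv0$. The bound \eqref{eq:sumrule} applies to
$W_{i,\mathcal I}$. By Proposition~\ref{prop:move}, on a good surface,
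\begin{equation}\label{eq:W}
W_{i,\mathcal I}<1\ \Longrightarrow\ \gamma_i\text{ lies within $D$ of }
\textstyle\bigcup_{i'\in\mathcal I}\gamma_{i'} .
\end{equation}
In particular $W_{i,\emptyset}\ge1$.

An expected sum over tuples and $\alpha$ is an integral over the cover of
$\Mg$ on which these curves are labelled. There $\partial_\alpha$ is
divergence-free, and our integrands have compact support, by (G1) and the
bounds on lengths. Let $a$ be supported where $W=W_{i,\mathcal I}\ge1/4$,
and let $G$ be a bounded function of $(\ell_{i'})_{i'\in\mathcal I}$.
Inserting $1=\sum_\alpha\psi_\alpha/W$ and integrating by parts $N$ times
gives
\begin{equation}\label{eq:ibp}
\E_g\sum\nolimits^*aG\,V^{(N)}(\ell_i)
=\E_g\sum\nolimits^*G\,V(\ell_i)\sum_\alpha
(-\partial_\alpha\circ\rho_\alpha^{-1})^N\frac{a\psi_\alpha}W .
\end{equation}

\emph{Bounds in absolute value.} The \emph{pattern} of a tuple is the set
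of pairs $(i,\mathcal I)$ with $W_{i,\mathcal I}\ge1/2$. For a given
pattern define
\[
a=\chi_0\prod_i\omega_0(\ell_i)
\prod_{\text{in pattern}}\sigma(4W_{i,\mathcal I}-1)
\prod_{\text{not in pattern}}\sigma(2-2W_{i,\mathcal I}),
\]
where the fixed Gevrey cutoff $0\le\omega_0\le1$ equals $1$ on $[L-3,L+3]$
and is supported in $[L-4,L+4]$. Then $a$ is tame, and $a^{2k+1}=\chi$ on
the relevant tuples with this pattern.

Let $i_1,\dots,i_r$ be a longest sequence such that every
$(i_b,\{i_1,\dots,i_{b-1}\})$ is in the pattern. By \eqref{eq:W}, $r_D\le r$
wherever $a>0$. Bound the factors outside this sequence by $K^{O(1)}$. Then
apply \eqref{eq:ibp} with $N=1$ to $i_r,\dots,i_1$ in turn, with
$V'=|u_{i_b}|$ and with $G$ the product of the preceding factors. After
taking absolute values, each step replaces $|u_{i_b}|$ by $K^{O(1)}h$ and
lowers the power of $a$ by one. So the pattern contributes to
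$\E_g\chi\sum^*\prod|u_i|$ at most
\begin{equation}\label{eq:pattern}
K^{O(1)}h^r\sup_M\#\{\text{tuples with }a>0\}.
\end{equation}
By Corollary~\ref{cor:rank}, or by (G3) if $r=m$, this is at most
$K^{O(1)}\mu^r$. Applying this to each way in which members of a tuple can
coincide proves \eqref{eq:positive}.

\emph{Cancellation.} Let $W_i$ correspond to taking all the other indices
for $\mathcal I$, and put $\theta_i=\sigma(4W_i-1)$. Insert
\[
1=\sum_{i\le j}\theta_i\prod_{i'<i}(1-\theta_{i'})+\prod_{i\le j}(1-\theta_i).
\]
To the $i$-th term apply \eqref{eq:V} and \eqref{eq:ibp} with $N=K$,
absorbing $\chi$, the $\theta$'s and $\omega(\ell_i)$ into $a$. Each
surface has $e^{O(K)}$ tuples and curves $\alpha$. So the result is at most
$K^{O(K)}R_0^{1-K}\le e^{-K}$, if $C_0$ is large.

The last term involves only patterns with $W_i<1/2$ for all $i\le j$. Where
$a>0$, \eqref{eq:W} shows that repeating $\gamma_{j+1},\dots,\gamma_m$
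produces a covered $(2m-j)$-tuple in which $\gamma_1$ occurs once. If
$r\ge m-j/2$, Proposition~\ref{prop:count} bounds \eqref{eq:pattern} by
\[
K^{O(1)}g^{-\delta}h^re^{(m-j/2)L}\le K^{O(1)}g^{-\delta}\mu^{m-j/2}.
\]
If $r<m-j/2$, Corollary~\ref{cor:rank} bounds it by
$K^{O(1)}g^{-\delta}\mu^r$.
\end{proof}

\subsection{Splitting the indicator function}
Now let $L=\log X\le K^{1/4k}$ and $h=H/X$. Let $f$ be the indicator
function of $(L,\log(X+H)]$, so that $\Psi_M(X;H)=\Psi(f)$. Take a fixed
Gevrey cutoff $\omega$ equal to $1$ on $[L,L+1]$ and supported in
$[L-1,L+2]$. For $R\ge R_0$ put
\[
f_R=\omega\cdot(f*\varphi_R),\qquad f^R=f-f_R,\qquad w(\ell)=2\ell f^R(\ell).
\]
Then $f^R$ and $w$ are oscillating, and
\begin{gather*}
|f^R|\ll1,\qquad\|f^R\|_1\ll\min(h,1/R),\qquad|f_R^{(i)}|\ll hR^{i+1},\\
I(f_R)=H+O(h/X+e^{-K}).
\end{gather*}

Let $\|\cdot\|$ denote either the $L^{2k}$ norm on $\G$ or the $L^{2k}$
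norm in the Poisson model. With $\mu=X\min(h,1/R)$ and $\mu'=\mu/\sqrt X$,
we claim that
\begin{equation}\label{eq:norms}
\begin{split}
\|\Theta(w)\|&\le K^{O(1)}(\mu^{1/2k}+\mu^{1/2}),\\
\|\Psi(f^R)-\Theta(w)\|&\le K^{O(1)}\big((\mu')^{1/2k}+\mu'\big),
\end{split}
\end{equation}
with exponents independent of $R$. In the Poisson model these follow from
the cumulants, as in \eqref{eq:poisson}.

On $\G$, the first bound follows from \eqref{eq:positive} if $\mu\le1$.
Otherwise expand $\Theta(w)^{2k}$ according to which geodesics coincide. A
partition with $m$ blocks, $j$ of them singletons, has $m-j/2\le k$. Use
\eqref{eq:off} if $j\ge1$, and \eqref{eq:positive} if $j=0$. For the second
bound, apply \eqref{eq:positive} at length $L/n$ to $2\ell f^R(n\ell)$, for
each $2\le n\le K^2$. Larger $n$ do not occur, by (G1).

\subsection{Short intervals: the diagonal term}
Suppose $h<K^{-C_1}$, so that $X>K^{C_1}$, and take $R=R_0$. By
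Proposition~\ref{prop:low},
\[
\|\Psi(f_R)-H\|\le K^{O(1)}h\sqrt X=K^{O(1)}\sqrt{hH}.
\]
Together with \eqref{eq:norms}, for $C_1$ large this gives
\begin{equation}\label{eq:reduce}
\|\Psi(f)-H-\Theta(w)\|\le K^{-1}\sqrt H .
\end{equation}

Expand $\E_g\chi\Theta(w)^j$, for $j\le2k$, over partitions. Those with a
singleton contribute $O(K^{-1}H^{j/2})$, by \eqref{eq:off}. Consider one
with $m\le j/2$ blocks, of sizes $b\ge2$. Let $\omega'$ be a Gevrey cutoff
equal to $1$ on $[L-1,L+2]$ and supported in $[L-2,L+3]$. Put
$u_b=\omega'\cdot(w^b*\varphi_R)$. Then $w^b-u_b$ is oscillating, so by
\eqref{eq:off} we may replace each $w^b$ by $u_b$, at a cost
$K^{O(1)}g^{-\delta}H^m$.

The function $u_b$ and its first four derivatives are at most $K^{O(1)}h$.
By (G3), $\Theta(|u_b|)\le K^{O(1)}H$ on good surfaces. So dropping the
condition that the geodesics be distinct costs $K^{O(1)}H^m/X$. By (G3)
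again, $\Theta(u_b)=\Psi(u_b/2\ell)+O(K^{O(1)}h\sqrt X)$, while
$I(u_b/2\ell)=\int w^b\,d\nu+O(K^{O(1)}h+e^{-K})$.
Proposition~\ref{prop:low} and \eqref{eq:gap} therefore give
\[
\E_g\,\chi\Big|\Theta(u_b)-\int w^b\,d\nu\Big|
\le K^{O(1)}H(X^{-1/2}+g^{-1}).
\]
So the partition contributes
$\E_g(\chi)\prod\int w^b\,d\nu+O(K^{-1}H^m)$, if $C_1$ is large. Since
$\int w\,d\nu=O(e^{-K})$, summing over partitions yields
\[
\E_g\chi\Theta(w)^j=\E_g(\chi)\,\E_\infty\Theta(w)^j+O(K^{-1}H^{j/2}),
\qquad j\le2k .
\]
These moments are $O(L^jH^{j/2})$. For $j\le k$, Cauchy--Schwarz and
\eqref{eq:PG} allow us to replace $\chi$ by $\one_\G$ on the left, and
$\E_g(\chi)$ by $1$ on the right. With \eqref{eq:reduce} and H\"older's
inequality,
\begin{equation}\label{eq:final}
\E_g\one_\G(\Psi(f)-H)^j=\E_\infty(\Psi(f)-H)^j+O(K^{-1/2}L^jH^{j/2}).
\end{equation}

\subsection{Long intervals}
Suppose $h\ge K^{-C_1}$, and take $R=K^{C_2}$. Then
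$\mu\le HK^{C_1-C_2}$. For $C_2$ large, \eqref{eq:norms} gives
$\|\Psi(f^R)\|\le K^{-1}\sqrt H$.

Apply Proposition~\ref{prop:low} to $f_R$, with
$B\sqrt X\ll R^5\sqrt H$. For $j\le2k$, the $j$-th moment of
$\Psi(f_R)-H$ on $\A$ agrees with its Poisson value up to
$O(K^{-1}H^{j/2})$. That value is $O(L^jH^{j/2})$ by \eqref{eq:poisson}.
For $j\le k$ we replace $\A$ by $\G$ using Cauchy--Schwarz, and restore
$\Psi(f^R)$ using H\"older's inequality. This gives \eqref{eq:final} again.

Since $L^j\le K^{1/4}$, Theorem~\ref{thm:moments} follows with
$c=\kappa/5k$. Theorem~\ref{thm:main} is the case $j=k=2$, combined with
\eqref{eq:cumulants}. \qed

\subsection{Proof of Corollary~\ref{cor}}
(1) The Poisson cumulants of order $b\ge3$ are $O(HL^{b-1})$. With
\eqref{eq:cumulants}, the normalized Poisson moments tend to the Gaussian
ones. Apply Theorem~\ref{thm:moments} with $k\to\infty$ sufficiently
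slowly, and use the method of moments.

(2) Apply Theorem~\ref{thm:main} to dyadic intervals, and then the
inequalities of Minkowski and Chebyshev. The initial segment is harmless,
since $\E_g\Psi_M(6)\ll1$ by \cite{MP}.

(3) We have $\Psi_M(2X)\ll Y_F$ for $F(x)=XF_0(x/(L+1))$, where $F_0\ge0$
is a fixed even bump equal to $1$ on $[-1,1]$.
Proposition~\ref{prop:poly} and \eqref{eq:poissonY} give
$\E_g\Psi_M(2X)^4\ll X^{O(1)}$. By Cauchy--Schwarz, the complement of
$\G_g$ contributes $O(g^{-c/2}X^{O(1)})$. \qed

\section{Explaining the restrictions}

Both parts of Theorem~\ref{thm:limits} have a spectral explanation. Write
$L=\log X$, and $r_n=iy_n$ for the eigenvalues below $1/4$.

\subsection{The exceptional set}
Rare surfaces with a very small eigenvalue dominate the unrestricted
variance. If a geodesic of length at most $c_0/L$ bounds a one-holed torus,
with $c_0$ small, then the usual test function gives $\lambda_1\le1/L$
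\cite{Bus}. By the integration formula, the expected number of such
geodesics is $\gg1/(gL^2)$, and there are at most $g$ of them. The systole
is less than $X^{-1/6}$ with probability $O(X^{-1/3})$. So with probability
$\gg(gL)^{-2}$, we have $\lambda_1\le1/L$ and the systole is at least
$X^{-1/6}$.

On such a surface, \cite[Theorem 2]{WX} states that the number of primitive
oriented geodesics of norm at most $t\ge X$ is
\[
\Li(t)+\sum_{0<\lambda_n\le1/4}\Li(t^{1/2+y_n})+O(gt^{5/6}/\log t).
\]
Since $X^{y_1-1/2}\ge e^{-2}$ and $gX^{5/6}=o(H)$, it follows that
$\Psi_M(X;H)-H\gg H$. The mean square is therefore
$\gg H^2/(gL)^2\gg HX^{1/2}$, which proves part (1).

\subsection{The range of $X$}
When $L/g^2\to\infty$ there are too few eigenvalues to produce a variance
of size $HL$. Choose $T\to\infty$ with $T^7g^2=o(L)$, and put $H=X/T$.
Suppose the asymptotic formula in part (2) holds.

For $\phi\in C_c^\infty(0,1)$ let $u(\ell)=\phi((e^\ell-X)/H)$, and put
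\[
E_\phi=\Psi(u)-H\int\phi=-\int_0^1\phi'(v)\big(\Psi_M(X;vH)-vH\big)\,dv .
\]
By polarization, the products of the brackets at $v$ and $v'$ have integral
$(2\min(v,v')+o(1))HL$ over $\G_g$. So, with norms in $L^2(\G_g)$,
\begin{equation}\label{eq:Ephi}
\|E_\phi\|^2\sim2HL\int\phi^2 .
\end{equation}
Apply the trace formula to $F(x)=2\sinh(|x|/2)u(|x|)$. For real $r$ we have
$\widehat F(r)\ll\sqrt X\,T^3(1+|r|)^{-4}$. Hence
$E_\phi=A_\phi+O(\sqrt X\,T^3N_M)$, where
\[
A_\phi=H\sum_{0<\lambda_n<1/4}\int_0^1\phi(v)(X+vH)^{y_n-1/2}\,dv .
\]
By \eqref{eq:apriori} the remainder has norm $o(\sqrt{HL})$. For
$\phi\ge0$, integration by parts gives $|A_{\phi'}|\le A_\phi/T$. Therefore
$\|E_{\phi'}\|=o(\sqrt{HL})$, which contradicts \eqref{eq:Ephi} for
$\phi'$ when $\phi\ne0$. This proves part (2). \qed

\end{document}
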